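\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\el}{\mathsf e}
\newcommand{\di}{\mathsf d}
\newcommand{\gep}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{The sharp exponent of the three-dimensional Coulomb gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1980 Baranovskii, Shklovskii and Efros predicted that, in the ground state of a three-dimensional Coulomb glass, the density of states at distance $\gep$ from the Fermi level behaves like $\exp(-\gep^{-1+o(1)})$, rather than like $\gep^2$. They also predicted that the density of compact electron--hole pairs vanishes at zero energy, but more slowly than any power. We prove both statements for the Coulomb glass with integer charges and uniform random offsets, the standard model of granular metals and nanocrystal arrays. No parameter is taken to be small or large. The results hold for the lattice Coulomb interaction with any charging energy, zero included, and for the $1/r$ interaction used in simulations. The proof combines the Brunn--Minkowski inequality with an exact change of measure that acts on the two-body interaction. A multiscale argument then controls the marginal dipole--dipole coupling in the presence of all many-electron excitations.

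\medskip\noindent
\textit{2020 Mathematics Subject Classification:} 82B44, 60K35, 52A40.

\noindent
\textit{Keywords:} Coulomb glass, Coulomb gap, dipole gap, Voronoi cells.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quadratic and exponential Coulomb gaps}
When localized electrons interact through an unscreened Coulomb potential, the stability of the ground state depletes the single-particle density of states $g(\gep)$ near the Fermi level. Efros and Shklovskii \cite{ES} considered the transfer of one electron and obtained the law $g(\gep)\approx\gep^2$ in three dimensions. Efros \cite{E} then noticed that transitions involving several electrons should make the gap much deeper, and proposed $g(\gep)\approx \exp(-c\gep^{-1/2})$. The analysis was completed by Baranovskii, Shklovskii and Efros \cite{BSE}, whose prediction is
\begin{equation}\label{eq:BSE}
\log \frac1{g(\gep)}\,\approx\, \frac1\gep\quad\text{ up to a power of }\log(1/\gep).
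\end{equation}

The purpose of this paper is to prove that the power of $\gep$ in \eqref{eq:BSE} is correct. We work with the version of the Coulomb glass in which each site is a metallic grain, carrying an arbitrary integer charge plus a uniform random offset \cite{ZS,CSS,KSL}.

\subsection{The model}
We write $f\cdot h$ and $|f|$ for the $\ell^2$ scalar product and norm. Two charge configurations on $\Z^3$ play a special role, the {\sl electron} and the {\sl dipole}:
\[
\el:=\ind_{\{0\}},\qquad \di:=\ind_{\{(1,0,0)\}}-\ind_{\{0\}}.
\]
The interaction is a convolution kernel $W(y)=(2\pi)^{-3}\int_{[-\pi,\pi]^3}\widehat W(k)e^{ik\cdot y}\,dk$. Set $\omega(k):=2\sum_{j}(1-\cos k_j)$. We assume:
\begin{itemize}
\item[(H1)] $\widehat W$ is even and continuous away from $0$, and $\omega\widehat W$ is bounded above and below by positive constants.
\item[(H2)] $W(y)=\kappa/|y|+h(y)+O(|y|^{-4})$ as $y\to\infty$, where $\kappa>0$ and $h$ is smooth and homogeneous of degree $-3$.
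\item[(H3)] The infimum $\lambda_*$ of $n\cdot Wn$ over the nonzero, finitely supported $n:\Z^3\to\Z$ satisfies $2\lambda_*>\max(\el\cdot W\el,\,\di\cdot W\di)$.
\end{itemize}
The first two conditions say that $W$ is a Coulomb kernel. The third prevents $\el$ and $\di$ from splitting into two cheaper pieces.

\begin{rem}\label{rem:ex}
The two usual kernels satisfy (H1)--(H3).

(a) Let $W=U\ind_{\{0\}}+G$, where $G$ is the Green function of the lattice Laplacian and $U\ge0$ is arbitrary. Then $\omega\widehat W=1+U\omega$, and (H2) is Duffin's expansion of $G$ \cite{D}. We have $\di\cdot W\di=2U+1/3$ and $G(0)=0.2527\ldots$. If $n$ has one nonzero entry, then $n\cdot Gn\ge G(0)$. Otherwise let $f$ equal the sign of $n$ at two sites of its support and vanish elsewhere. Then $n\cdot Gn\ge(n\cdot f)^2/|\nabla f|^2\ge 2/7$. Hence $\lambda_*\ge U+1/4$, which gives (H3).

(b) Let $W(0)=U\ge2$ and $W(y)=1/|y|$ for $y\ne0$. The case $U=2$ is the interaction simulated in \cite{CSS}. With $\vartheta_t(k):=\sum_{j\in\Z}e^{-tj^2}\cos jk$,
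\[
\widehat W(k)=U+\int_0^\infty\big(\vartheta_t(k_1)\vartheta_t(k_2)\vartheta_t(k_3)-1\big)\frac{dt}{\sqrt{\pi t}} .
\]
By Poisson summation, $\widehat W-4\pi/|k|^2$ is bounded. By Jacobi's product formula, $\vartheta_t(k)\ge\vartheta_t(\pi)>0$. So $\min\widehat W=U-M$, where $M=1.7475\ldots$ is the Madelung constant of rock salt, and (H1) follows. Condition (H2) is clear, and (H3) reads $\lambda_*>U-1$. If $|n|^2\ge4$, then $n\cdot Wn\ge4(U-M)>U-1$. Otherwise $n$ consists of $j\le3$ unit charges, and $n\cdot Wn\ge jU-2(j-1)\ge U$.
\end{rem}

On the torus $\Lambda=(\Z/L\Z)^3$ we use the Ewald periodization $W_L$. This is the convolution operator with symbol $\widehat W(k)$ for $k\neq0$ and $L^2$ for $k=0$. By (H1), the kernels of $W_L$ and $W_L^{-1}$ converge pointwise, as $L\to\infty$, to those with symbols $\widehat W$ and $1/\widehat W$. Put
\[
\|n\|^2:=n\cdot W_Ln,\qquad \|f\|_*^2:=f\cdot W_L^{-1}f .
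\]
The offsets $(a_i)_{i\in\Lambda}$ are independent and uniform on $[0,1)$ under $\bbP$, and the Hamiltonian is
\begin{equation}
H(n):=\tfrac12\|n+a\|^2,\qquad n\in\Z^\Lambda .
\end{equation}
Let $n^*$ be the almost surely unique minimizer and let $\phi:=W_L(n^*+a)$ be its potential. The energy of the {\sl excitation} $m\in\Z^\Lambda$ is
\begin{equation}
E_m=E_m(\phi):=H(n^*+m)-H(n^*)=m\cdot\phi+\tfrac12\|m\|^2\ \ge0,
\end{equation}
and excitations interact according to
\begin{equation}\label{eq:add}
E_{m+n}=E_m+E_n+m\cdot W_Ln .
\end{equation}
The law of $E_m$ is unchanged if $m$ is replaced by $-m$ or by a translate $m^y:=m(\cdot-y)$. Thus $\bbP(E_\el\le\gep)$ is the integrated density of states, for electrons and holes alike, and $\bbP(E_\di\le \gep)$ is its analog for nearest-neighbor pairs.

\subsection{The dipole argument}\label{sec:heur}
We recall the reasoning of \cite{E,BSE}, which also guides our proof. Suppose for a moment that pairs are independent and have a positive density at zero energy. An added electron creates a field $r^{-2}$ at distance $r$, and it flips the suitably oriented pairs whose energy is below that value. There are about $R$ such pairs at distance of order $R$, and together they release an energy of order $1/R$. The event $E_\el\le\gep$ therefore requires these pairs to be absent up to $R\approx1/\gep$, which has probability $e^{-c/\gep}$.

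The same count applies to a pair, whose field is $r^{-3}$. It gives a number of order one at each dyadic scale, so the dipole--dipole interaction is {\sl marginal}. Pairs then deplete one another. In \cite{BSE} a self-consistent calculation makes this depletion logarithmic, and this produces the correction in \eqref{eq:BSE}.

There are two obstacles to a proof. First, there is no independence in the ground state. Second, a pair interacts with {\sl all} excitations, including those that move many electrons. If each scale cost a constant factor, the density of pairs would vanish like a power of the energy. Without a small parameter that power could be large enough to destroy the argument.

\subsection{Earlier work}
The law \eqref{eq:BSE} has not been confirmed numerically. Simulations see powers of $\gep$ somewhat larger than $2$ \cite{MRD}; for the kernel in Remark~\ref{rem:ex}(b), the value reported in \cite{CSS} is $2.4$. In \cite{ESS} it is argued that the exponential regime lies beyond accessible system sizes. Replica mean-field theory yields a quadratic gap \cite{MP}. We refer to \cite{MW} for a discussion of many-particle stability and to \cite{S} for a recent account of the problem. We know of no published proof of an exponential gap for a Coulomb glass.

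\subsection{The results}
Assume (H1)--(H3).

\begin{theorem}\label{th:main}
There is $C>0$ with the following property. For every $\eta>0$, every $\gep\le\gep_0(\eta)$ and every $L\ge L_0(\gep,\eta)$,
\begin{equation}\label{eq:main}
\exp(-C/\gep)\,\le\,\bbP(E_\el\le\gep)\,\le\,\exp\big(-\gep^{-1+\eta}\big).
\end{equation}
\end{theorem}

The upper bound rests on the second prediction of \cite{BSE}, namely that pairs have a gap which is shallower than any power.

\begin{theorem}\label{th:dip}
There is $C>0$ with the following property. For every $\eta>0$, every $\gep\le\gep_0(\eta)$ and every $L\ge L_0(\gep,\eta)$,
\begin{equation}
\gep^{1+\eta}\,\le\,\bbP(E_\di\le\gep)\,\le\,C\gep\,\big(\log(1/\gep)\big)^{-1/3}.
\end{equation}
\end{theorem}

\begin{rem}
As we shall see, $\phi$ is uniform on a symmetric convex body. The density $g_L$ of $E_\el$ is therefore non-decreasing on $[0,W_L(0)/2]$. So $\bbP(E_\el\le\gep)\le\gep g_L(\gep)\le\bbP(E_\el\le2\gep)$ for small $\gep$, and \eqref{eq:main} holds for $g_L(\gep)$ as well.
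\end{rem}

\begin{rem}
We do not identify the logarithmic correction in \eqref{eq:BSE}. Nor does the proof cover the model with occupation numbers in $\{0,1\}$, for which \eqref{eq:BSE} was first derived, because the convexity used below is not available there.
\end{rem}

Section~\ref{sec:core} introduces the tools and reduces both theorems to four propositions. These are proven in Sections~\ref{sec:soft}--\ref{sec:charge}.

\section{Convexity, change of measure and stability arguments}\label{sec:core}

From now on, every estimate is understood to hold {\sl for $L$ large enough, depending on all the other parameters}. The constants $c,C$ never depend on $L$. We choose the unit of energy so that $\omega\widehat W\ge1$. Then
\begin{equation}\label{eq:dir}
\|f\|_*^2\le\cE(f):=|\nabla f|^2+L^{-2}|f|^2,\qquad \|\ind_{\{i\}}\|_*^2\le7,\qquad |n|^2\le13\|n\|^2 .
\end{equation}
We write $B_\rho:=\{y:|y|_\infty\le\rho\}$ and $\square_\ell:=\{0,\dots,\ell-1\}^3$.

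\subsection{The cost of a stability margin}
For a positive definite matrix $A$ on $\R^\Lambda$ let
\[
\cV(A):=\big\{\phi:\ n\cdot\phi+\tfrac12n\cdot An\ge0\text{ for all }n\in\Z^\Lambda\big\}.
\]
This is the image under $A$ of the Voronoi cell of $\Z^\Lambda$ for the quadratic form $A$ \cite{V}. That cell is a fundamental domain, so
\begin{equation}\label{eq:det}
\operatorname{vol}\cV(A)=\det A .
\end{equation}
The point $n^*+a$ is the shortest representative of $a$ modulo $\Z^\Lambda$. Hence $\phi$ is uniform on $\cV:=\cV(W_L)$.

For $g:\Z^\Lambda\to[0,\infty)$ with $g(0)=0$, define the {\sl cost}
\[
\cQ(g):=-\log\bbP\big(E_n\ge g(n)\text{ for all }n\big).
\]
For a quadratic form $D(n)=\sum_jt_j(f_j\cdot n)^2$ with $t_j\ge0$, set $\Tr D:=\sum_jt_j\|f_j\|_*^2$. Note that $D(n)\le\Tr D\,\|n\|^2$.

\begin{lemma}\label{lem:Q}
\begin{enumerate}
\item $\cQ$ is non-decreasing and convex, and $\cQ(0)=0$.
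\item If $D\le\frac\theta2\|\cdot\|^2$ with $\theta<1$, then $\cQ(D)\le2\Tr D/(1-\theta)$.
\item For $x,M,t>0$, $S\subset\Lambda$ and $f\in\R^\Lambda$,
\begin{align}
\bbP\big(\exists n:\ E_n\le x,\ |n\ind_S|^2\ge M\big)&\le28\,x|S|/M,\label{eq:sites}\\
\bbP\big(\exists n:\ E_n\le x,\ |f\cdot n|\ge t\big)&\le4x\|f\|_*^2/t^2.\label{eq:field}
\end{align}
\item Let $\cF\subset\Z^\Lambda\setminus\{0\}$ and $p(x):=\bbP(\exists n\in\cF:E_n\le x)$. Then $-x^{-1}\log(1-p(x))$ is non-decreasing in $x>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $\cK(g):=\{\phi:E_n(\phi)\ge g(n)\ \forall n\}$ satisfy
\[
(1-t)\cK(g)+t\cK(g')\subset\cK\big((1-t)g+tg'\big).
\]
So (1) follows from the Brunn--Minkowski inequality \cite{Sch}, in the form $\operatorname{vol}((1-t)X+tY)\ge(\operatorname{vol}X)^{1-t}(\operatorname{vol}Y)^t$. Statement (4) is (1) for the functions $x\ind_\cF$.

For (2), view $D$ as a matrix. Then $\cK(D)=\cV(W_L-2D)$, so conditioning on a quadratic margin just changes the interaction. By \eqref{eq:det}, $\cQ(D)=-\log\det(1-2W_L^{-1}D)$. The eigenvalues of $2W_L^{-1}D$ lie in $[0,\theta]$ and sum to $2\Tr D$, which gives (2).

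It follows that $\bbP(\exists n:E_n<D(n))\le4\Tr D$ for every $D$: use (2) with $\theta=1/2$ if $\Tr D\le1/4$, the other case being trivial. For (3), take $D=x'|n\ind_S|^2/M$ or $D=x'(f\cdot n)^2/t^2$ and let $x'\downarrow x$.
\end{proof}

\subsection{A substitute for independence}

\begin{lemma}\label{lem:avoid}
Let $m_0,\dots,m_k$ be nonzero integer vectors with disjoint supports. Let $t_1,\dots,t_k>0$ have sum $T\ge1$. Suppose that $\bbP(E_{m_j}\le t_j/T)\ge\alpha t_j/T$ for all $j\ge1$, where $\alpha\in(0,1]$. Then for every $\delta>0$
\[
\bbP\big(E_{m_0}\le\delta,\ E_{m_j}\ge t_j\text{ for all }j\ge1\big)\le7\delta\, e^{-c\alpha^2T},
\]
where $c>0$ depends only on $W$.
\end{lemma}

\begin{proof}
The projection of $\cV$ that forgets the coordinates in $S\subset\Lambda$ is contained in the cell of the principal submatrix $(W_L)_{S^c}$. By \eqref{eq:det}, Jacobi's identity and Hadamard's inequality, its volume is at most
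\begin{equation}\label{eq:proj}
\det (W_L)_{S^c}=\det W_L\,\det(W_L^{-1})_S\le7^{|S|}\det W_L .
\end{equation}
Let $X$ be the projection that forgets one site of the support of $m_0$. Let $\mu$ be Lebesgue measure on $X$ divided by $\det W_L$, so that $\mu(X)\le7$. For $j\ge1$, $E_{m_j}$ is a nonnegative affine function on $X$. Put $X_j:=\{E_{m_j}<t_j/T\}\subset X$.

The fibers of $\cV$ over $X$ have length at most $W_L(0)$. Therefore $\sigma:=\sum_j\mu(X_j)\ge\alpha/W_L(0)$. For $j\ne l$, pick one coordinate in the support of $m_j$ and one in that of $m_l$. On $X_j\cap X_l$, given the other coordinates, these two lie in a rectangle of area at most $t_jt_l/T^2$. By \eqref{eq:proj}, $\mu(X_j\cap X_l)\le7^3t_jt_l/T^2$. The Cauchy--Schwarz inequality now gives
\[
\mu\Big(\bigcup_jX_j\Big)\ge\frac{\sigma^2}{\sigma+7^3}\ge c\alpha^2\mu(X).
\]
The function $s\mapsto\mu(E_{m_j}\ge st_j\ \forall j\ge 1)/\mu(X)$ is log-concave by Brunn--Minkowski. It equals $1$ at $s=0$ and is at most $1-c\alpha^2$ at $s=1/T$. So it is at most $e^{-c\alpha^2T}$ at $s=1$. Finally, the fibers of $\cV\cap\{E_{m_0}\le\delta\}$ have length at most $\delta$.
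\end{proof}

\subsection{Four propositions}
Call a finitely supported integer vector $m$ {\sl polar} if its charge $\sum_ym_y$ or its moment $\sum_yy\,m_y$ is nonzero. Every polar excitation has a gap.

\begin{proposition}\label{pr:polar}
If $m$ is polar and $\delta\le\delta_0(m)$, then $\bbP(E_m\le\delta)\le\delta(\log(1/\delta))^{-1/3}$.
\end{proposition}

In the other direction, $m$ can be made soft once the other excitations are protected against its field. For $0<\delta<x_0$ set
\begin{equation}
g^m_{\delta}(n):=|n\cdot W_Lm|\ \ind_{\{\delta<|n\cdot W_Lm|\le x_0\}} .
\end{equation}

\begin{proposition}\label{pr:soft}
Let $m\in\{\el,\di\}$. There is $K\ge 1$ such that, for every $x_0>0$, there is $c>0$ for which
\[
\bbP(E_m\le3\delta)\ge c\,\delta\exp\big(-\cQ(Kg^m_\delta)\big)\qquad\text{for all small }\delta .
\]
\end{proposition}

It remains to estimate the two costs. The first estimate is the heart of the paper: the cost per scale of a dipole tends to zero.

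\begin{proposition}\label{pr:dip}
For every $K\ge1$ there is $x_0>0$ such that, for every $\eta>0$, we have $\cQ(Kg_\delta^\di)\le\eta\log(1/\delta)$ for all small $\delta$.
\end{proposition}

\begin{proposition}\label{pr:el}
For every $K\ge 1$ there are $x_0,C>0$ such that $\cQ(Kg_\delta^\el)\le C/\delta$ for all small $\delta$.
\end{proposition}

Theorem~\ref{th:dip} follows at once from Propositions~\ref{pr:polar}, \ref{pr:soft} and \ref{pr:dip}. The lower bound in Theorem~\ref{th:main} follows from Propositions~\ref{pr:soft} and~\ref{pr:el}.

\subsection{The upper bound in Theorem~\ref{th:main}}
Fix $\eta\in(0,1/7)$. Let $R$ be large and $Y:=2\Z^3\cap[R,2R]^3$. By (H2) there is $c_1>0$ such that, with $\tau:=c_1R^{-2}$,
\begin{equation}\label{eq:int}
\el\cdot W_L\di^y\le-3\tau,\qquad|\di^y\cdot W_L\di^{y'}|\le C|y-y'|^{-3}\qquad(y\ne y'\in Y).
\end{equation}
Set $k:=\lceil R^{1-7\eta}\rceil$ and $r:=R^{2/3+\eta}$, and let $Z:=\{y\in Y:E_{\di^y}<\tau\}$.

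Suppose first that $Z$ contains points $y_1,\dots,y_k$ at mutual distance at least $r$. Apply \eqref{eq:add} and \eqref{eq:int} to $n=\el+\sum_j\di^{y_j}$. This gives
\[
0\le E_n\le E_\el-2k\tau+Ckr^{-3}\log R\le E_\el-k\tau .
\]
Hence $E_\el>\gep:=\frac12c_1R^{-1-7\eta}$.

On the event $E_\el\le\gep$, the set $Z$ is therefore covered by $k$ balls of radius $r$ centered in $Y$. There are at most $|Y|^k$ choices for these balls. For each choice, the uncovered part $Y'$ of $Y$ has at least $|Y|/2$ points, because $kr^3\le2R^{3-4\eta}$.

Apply Lemma~\ref{lem:avoid} to $m_0=\el$ and the dipoles $\di^y$, $y\in Y'$, with all $t_j$ equal to $\tau$. Then $T\ge cR$ and $t_j/T=1/|Y'|$. By Theorem~\ref{th:dip} we may take $\alpha=|Y'|^{-\eta}\ge cR^{-3\eta}$. We obtain
\[
\bbP(E_\el\le\gep)\le7\exp\big(CR^{1-7\eta}\log R-cR^{1-6\eta}\big)\le\exp\big(-c'\gep^{-\frac{1-6\eta}{1+7\eta}}\big).
\]
Since $\eta$ is arbitrary, this is the upper bound in \eqref{eq:main}.\qed

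\section{Making an excitation soft (proof of Proposition~\ref{pr:soft})}\label{sec:soft}

\subsection{Near and far fields}
Fix a smooth function $\chi$ on $\R^3$ that equals $1$ on $[-\frac12,\frac12]^3$ and vanishes outside $[-1,1]^3$. Put $\chi_\rho:=\chi(\cdot/\rho)$. For a finitely supported $m$ and $\rho\ge\rho_0(m)$, split its potential as
\begin{equation}\label{eq:split}
W_Lm=f_\rho+u_\rho,\qquad f_\rho:=\chi_\rho\,W_Lm .
\end{equation}
Thus $f_\rho$ is supported in $B_\rho$, and $u_\rho$ vanishes on the support of $m$.

\begin{lemma}\label{lem:tail}
We have $\|u_\rho\|_*^2\le C_m/\rho$. If $m=\di$ and $\rho_1,\dots,\rho_J$ satisfy $\rho_{j+1}\ge2\rho_j$, then
\begin{equation}\label{eq:orth}
\sum_{j\le J}\rho_j^3\,(u_{\rho_j}\cdot n)^2\le C\|n\|^2\qquad\text{for all }n\in\R^\Lambda,
\end{equation}
with $C$ independent of $J$. In particular, $\|u_\rho\|_*^2\le C\rho^{-3}$ when $m=\di$.
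\end{lemma}

\begin{proof}
Any linear combination $u$ of the $u_\rho$ has the form $W_Lm'-f$. Here $m'$ is a multiple of $m$, and $f$ has a fixed finite support and converges as $L\to\infty$. Denote limits on $\Z^3$ by a bar. Then
\[
\|u\|_*^2=m'\cdot W_Lm'-2m'\cdot f+f\cdot W_L^{-1}f\ \longrightarrow\ \int\frac{|\widehat{\bar u}|^2}{\widehat W}\frac{dk}{(2\pi)^3}\le|\nabla\bar u|^2 .
\]
The gradient of $\bar u_\rho$ vanishes on $B_{\rho/2-1}$. By (H2) it is $O(|y|^{-2})$ in general, and $O(|y|^{-3})$ if $m=\di$. This proves the first claim.

For $m=\di$ we get $|\nabla\bar u_{\rho_j}\cdot\nabla\bar u_{\rho_l}|\le C\max(\rho_j,\rho_l)^{-3}$. Consequently,
\[
\lim_{L\to\infty}\Big\|\sum_j\beta_j\rho_j^{3/2}u_{\rho_j}\Big\|_*^2\le C\sum_{j,l}2^{-3|j-l|/2}|\beta_j\beta_l|\le C'\sum_j\beta_j^2 .
\]
The convergence is that of a $J\times J$ Gram matrix, so it is uniform over unit vectors $\beta$. Inequality \eqref{eq:orth} follows by duality.
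\end{proof}

The next lemma is a local form of (H3).

\begin{lemma}\label{lem:loc}
Let $0<\lambda<\lambda_*$ and $\rho\ge1$. There is $\rho'>\rho$ such that $\|z\|^2\ge\lambda$ for every $z\in\R^\Lambda$ that is integer-valued on $B_{\rho'}$ and not identically zero on $B_\rho$.
\end{lemma}

\begin{proof}
Put $N:=\lceil13\lambda\rceil$ and $\zeta:=(\sqrt{\lambda_*}-\sqrt\lambda)/2$. Let $r_0:=\rho$. Given $r_j$, choose $r_{j+1}>2r_j$ so that $\|u_{r_{j+1}}\|_*\le\zeta$ for each of the finitely many integer vectors $m$ supported in $B_{r_j}$ with $|m|^2\le N$. Take $\rho':=r_N$.

Suppose that $\|z\|^2<\lambda$. Then $|z|^2<N$ by \eqref{eq:dir}, so $z$ vanishes on $B_{r_{j+1}}\setminus B_{r_j}$ for some $j<N$. Let $m:=z\ind_{B_{r_j}}\ne0$, and let $f=f_{r_{j+1}}$ be its near field. Then $z\cdot f=\|m\|^2$ and $\|f\|_*\le\|m\|+\zeta$. Hence $\|z\|\ge\|m\|-\zeta\ge\sqrt\lambda$ for $L$ large, a contradiction.
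\end{proof}

\subsection{Proof of Proposition~\ref{pr:soft}}
Let $v:=W_Lm$. By (H3) we can fix $\lambda<\lambda_*$ and $\theta_0<\theta<1$ such that
\[
\lambda\le\|m\|^2\le2\theta_0\lambda .
\]
Set $K:=2/(1-\theta)$. Given $x_0$, choose $\rho$ so large that $u:=u_\rho$ satisfies
\[
\|u\|_*\le(\theta-\theta_0)\sqrt\lambda\qquad\text{and}\qquad\|u\|_*^2\le\theta x_0/2 .
\]
Write $f:=f_\rho$ and take $\rho'$ from Lemma~\ref{lem:loc}.

Let $\Pi$ be the orthogonal projection, for the norm $\|\cdot\|$, onto the span of $m$ and the vectors $W_L^{-1}\ind_{\{i\}}$, $i\in B_{\rho'}$. The vector $z=\Pi n$ agrees with $n$ on $B_{\rho'}$, and it has the same scalar products as $n$ with $v$, $f$ and $u$. Define
\[
g(n):=g^m_\delta(n)+\tfrac\theta2\|\Pi n\|^2 .
\]

{\it Step 1: the cost of $g$.} The rank of $\Pi$ is bounded independently of $L$ and $\delta$, and $\theta/(1-1/K)<1$. By Lemma~\ref{lem:Q}(1)--(2),
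\begin{equation}\label{eq:costg}
\cQ(g)\le\frac1K\cQ(Kg^m_\delta)+\Big(1-\frac1K\Big)\cQ\Big(\frac{\theta\|\Pi\cdot\|^2}{2(1-1/K)}\Big)\le\cQ(Kg_\delta^m)+C .
\end{equation}

{\it Step 2: two deterministic bounds.} We claim that
\begin{align}
|f\cdot n|&\le2g(n)&&\text{if }n\ind_{B_\rho}\notin\{0,m,-m\},\label{eq:near}\\
|v\cdot n|&\le\delta+g(n)&&\text{if }n\ind_{B_\rho}=0.\label{eq:far}
\end{align}
In the first case, Lemma~\ref{lem:loc} applies to $z=\Pi n$ and to $z\pm m$. Therefore
\[
2|v\cdot z|\le\|z\|^2+\|m\|^2-\lambda\le\|m\|^2\|z\|^2/\lambda\le2\theta_0\|z\|^2 .
\]
Also $|u\cdot z|\le\|u\|_*\|z\|\le(\theta-\theta_0)\|z\|^2$. Since $f=v-u$, this proves \eqref{eq:near}.

In the second case only $|v\cdot n|>x_0$ needs an argument. Here $v\cdot n=u\cdot z$, so $|v\cdot n|\le(u\cdot z)^2/x_0\le\frac\theta2\|z\|^2$.

{\it Step 3: a translation.} Since $g$ is even, $\cK(g)$ is a symmetric convex set, and $|m\cdot\xi|\le\|m\|^2/2$ on it. The marginal of $m\cdot\xi$ is even and log-concave. Hence the slab $\cK':=\{\xi\in\cK(g):|m\cdot\xi|\le\delta\}$ carries at least a fraction $s:=2\delta/\|m\|^2$ of the volume of $\cK(g)$. Assume $s\le1/2$, and for $\xi\in\cK'$ put
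\[
\phi:=\xi-(\tfrac12-s)f .
\]
Since $m\cdot f=\|m\|^2$, we have $E_m(\phi)=m\cdot\xi+2\delta\in[\delta,3\delta]$. We check that $\phi\in\cV$.
\begin{itemize}
\item If $n\ind_{B_\rho}\notin\{0,\pm m\}$, then $E_n(\phi)\ge g(n)-|f\cdot n|/2\ge0$ by \eqref{eq:near}.
\item If $n\ind_{B_\rho}\in\{0,-m\}$, then $f\cdot n\le0$, so $E_n(\phi)\ge E_n(\xi)\ge g(n)$.
\item If $n=m+n'$ with $n'\ind_{B_\rho}=0$, then $E_n(\phi)\ge\delta+g(n')+v\cdot n'\ge0$ by \eqref{eq:add} and \eqref{eq:far}.
\end{itemize}
So $\cV\cap\{E_m\le3\delta\}$ contains a translate of $\cK'$, and $\bbP(E_m\le3\delta)\ge se^{-\cQ(g)}$. Together with \eqref{eq:costg}, this completes the proof.\qed

\section{The marginal estimates (proofs of Propositions~\ref{pr:polar} and \ref{pr:dip})}\label{sec:dip}

We first show that no fixed polar excitation has a positive density at zero energy. We then deduce that excitations of very low energy, whatever their size, consist mostly of non-polar clusters. Such clusters do not feel the far field of a dipole.

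\subsection{Proof of Proposition~\ref{pr:polar}}
Let $I(y):=m\cdot Wm^y$. If $m$ has charge $q\ne0$, then (H2) gives $I(y)\sim\kappa q^2/|y|$. If $m$ is neutral with moment $p\neq0$, Taylor's formula gives
\[
I(y)=\kappa\,\frac{|p|^2|y|^2-3(p\cdot y)^2}{|y|^5}+O(|y|^{-4}).
\]
In both cases there are an open cone and $c>0$ such that $I(y)\ge3t_y$ for all large $y$ in the cone, where $t_y:=c|y|^{-3}$. Fix a large integer $r_0$. Let $Y$ be the set of nonzero points of $r_0\Z^3$ in the cone with $|y|\le\delta^{-1/4}$. The vectors $m$ and $-m^y$, $y\in Y$, have disjoint supports, and $T:=\sum_{y\in Y}t_y$ is of order $\log(1/\delta)$.

For small $\delta$ we have $\delta\le t_y/T\le1/2$ for all $y\in Y$. If $E_m\le\delta$, then $E_{m-m^y}\ge0$ and \eqref{eq:add} force $E_{-m^y}\ge2t_y-\delta\ge t_y$ for all $y\in Y$.

Let $2\alpha:=(\log(1/\delta))^{-1/3}$, and suppose that $\bbP(E_m\le\delta)>2\alpha\delta$. By Lemma~\ref{lem:Q}(4),
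\[
\bbP(E_m\le x)\ge1-e^{-2\alpha x}\ge\alpha x\qquad\text{for }x\in[\delta,1/2].
\]
Lemma~\ref{lem:avoid} then yields $2\alpha\delta<7\delta\exp(-c(\log(1/\delta))^{1/3})$, which is false for small $\delta$.\qed

\subsection{Soft excitations are locally non-polar}

\begin{lemma}\label{lem:nonpolar}
For every $\zeta\in(0,1)$ there are $\ell^*$ and $x^*>0$ with the following property. For $x\le x^*$ and $L$ large, there is $\ell\le\ell^*$, possibly depending on $x$ and $L$, such that
\begin{equation}\label{eq:nonpolar}
\bbP\big(\exists n:\ E_n\le x,\ n\ind_{\square_\ell}\text{ is polar}\big)\le6\zeta x\ell^3 .
\end{equation}
\end{lemma}

\begin{proof}
Call $n$ {\sl soft} if $E_n\le x$, and call a site soft if it lies in the support of a soft $n$. Let
\[
\beta(\ell):=\frac1{x\ell^3}\,\bbP(\square_\ell\text{ contains a soft site}).
\]
By \eqref{eq:sites}, $0\le\beta(\ell)\le28$.

{\it Step 1: from one scale to the next.} Given $\ell$, we choose parameters in the following order, independently of $x$ and $L$.
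\begin{itemize}
\item $\cM$ is the finite set of polar vectors supported in $\square_\ell$ with $|m|^2<28/\zeta$, and $\zeta':=\zeta/|\cM|$.
\item $\delta\le1/2$ is such that $\bbP(E_m\le2\delta)\le\zeta'\delta$ for all $m\in\cM$ (Proposition~\ref{pr:polar}).
\item $\rho$ is such that the far field of each $m\in\cM$ satisfies $4\|u_\rho\|_*^2\le\zeta'\delta^2$ (Lemma~\ref{lem:tail}).
\item $\ell'$ is a multiple of $\ell$ with $168(\rho+\ell)\le\zeta\ell'$.
\end{itemize}
We claim that, for $x\le\delta$,
\begin{equation}\label{eq:step}
\bbP\big(\exists\text{ soft }n:\ n\ind_{\square_{\ell'}}\text{ is polar}\big)\le\big(\beta(\ell)-\beta(\ell')+5\zeta\big)\,x\ell'^3 .
\end{equation}

Tile $\square_{\ell'}$ by translates of $\square_\ell$, and let $N$ be the number of tiles containing a soft site. Then
\[
\bbP(N\ge2)\le\mathbb EN-\bbP(N\ge1)=(\beta(\ell)-\beta(\ell'))\,x\ell'^3 .
\]
By \eqref{eq:sites}, each of the following two events has probability at most $\zeta x\ell'^3$:
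\begin{itemize}
\item some soft $n$ has $|n\ind_{\square_{\ell'}}|^2\ge28/\zeta$;
\item some soft site of $\square_{\ell'}$ is within sup-distance $\rho+\ell$ of the complement.
\end{itemize}
Suppose that $N\le1$ and that neither event occurs. Then a soft $n$ that is polar on $\square_{\ell'}$ coincides with $m^y$ on $y+B_\rho$, for some $m\in\cM$ and $y\in\square_{\ell'}$. So \eqref{eq:step} follows once we show that, for each $m\in\cM$,
\begin{equation}\label{eq:iso}
\bbP(\exists\text{ soft }n:\ n\ind_{B_\rho}=m)\le3\zeta'x .
\end{equation}

By \eqref{eq:field}, the vectors with $|u_\rho\cdot n|\ge\delta$ contribute at most $\zeta'x$. Let $\cF$ be the family of all $n$ with $n\ind_{B_\rho}=m$ and $|u_\rho\cdot n|<\delta$. For $n\in\cF$, \eqref{eq:add} gives
\[
E_n=E_m+E_{n-m}+u_\rho\cdot n\ge E_m-\delta .
\]
In the notation of Lemma~\ref{lem:Q}(4), this shows that $p(\delta)\le\bbP(E_m\le2\delta)\le\zeta'\delta$. That lemma then gives $p(x)\le-\frac x\delta\log(1-\zeta'\delta)\le2\zeta'x$. This proves \eqref{eq:iso}.

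{\it Step 2: choosing the scale.} Let $\ell_0:=1$, $\ell_{j+1}:=\ell_j'$ and $k:=\lceil28/\zeta\rceil$. Take $\ell^*:=\ell_k$, and let $x^*$ be the smallest of the $k$ values of $\delta$ used. The differences $\beta(\ell_j)-\beta(\ell_{j+1})$, $j<k$, sum to at most $28$, so one of them is at most $\zeta$. By \eqref{eq:step}, the corresponding $\ell_{j+1}$ satisfies \eqref{eq:nonpolar}.
\end{proof}

In the rest of this section $v:=W_L\di$, and $f_\rho,u_\rho$ refer to $\di$.

\begin{lemma}\label{lem:level}
For every $K\ge1$,
\[
\lim_{x\to0}\ \limsup_{L\to\infty}\ \bbP\big(\exists n:\ E_n\le Kx,\ |v\cdot n|\ge x\big)=0 .
\]
\end{lemma}

\begin{proof}
Fix a large $A$ and let $r:=x^{-1/3}$. Take $\ell\le\ell^*$ from Lemma~\ref{lem:nonpolar}, applied with $\zeta=A^{-4}$ at energy $Kx$. Cover $B_{Ar}$ by disjoint translates of $\square_\ell$. For small $x$ they all lie in $B_{2Ar}$. Outside an event of probability $CK/A$, every $n$ with $E_n\le Kx$ has the following properties:
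\begin{enumerate}
\item $n$ vanishes on $B_{r/A}$, by \eqref{eq:sites};
\item $|n\ind_{B_{2Ar}}|^2\le A^4$, by \eqref{eq:sites};
\item $|u_{Ar}\cdot n|<x/2$, by \eqref{eq:field} and Lemma~\ref{lem:tail};
\item $n$ is non-polar on each tile, by \eqref{eq:nonpolar}.
\end{enumerate}
Consider a tile that meets the support of $n$. By (1) it is at distance at least $r/(2A)$ from the origin. By (H2), $f_{Ar}$ differs on this tile from an affine function by at most $C(A,\ell^*)r^{-4}$. By (4), affine functions on the tile are orthogonal to $n$. Since $|n_i|\le n_i^2$, property (2) gives
\[
|f_{Ar}\cdot n|\le C(A,\ell^*)A^4x^{4/3}<x/2
\]
for small $x$. With (3), this shows that $|v\cdot n|<x$. It remains to let $A\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:dip}}
Let $x_j:=8^{-j}x_0$, and let $J$ be the first index with $x_J\le\delta$. The functions
\[
h_j(n):=x_j\ind_{\{x_j<|v\cdot n|\le x_{j-1}\}},\qquad1\le j\le J,
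\]
have disjoint supports, and $g_\delta^\di\le8\sum_jh_j$. By convexity, for every $S\subset\{1,\dots,J\}$,
\begin{equation}\label{eq:two}
2\cQ(Kg_\delta^\di)\le\cQ\Big(16K\sum_{j\in S}h_j\Big)+\cQ\Big(16K\sum_{j\notin S}h_j\Big).
\end{equation}

{\it Each level in $S$ has bounded cost.} Let $\rho_j:=Ax_j^{-1/3}$ and
\[
D_j(n):=x_j|n\ind_{B_{\rho_j}}|^2+x_j^{-1}(u_{\rho_j}\cdot n)^2 .
\]
Then $h_j\le D_j$ on $\Z^\Lambda$, because either $n$ has a nonzero entry in $B_{\rho_j}$, or $v\cdot n=u_{\rho_j}\cdot n$. By \eqref{eq:dir} and Lemma~\ref{lem:tail},
\[
\Tr D_j\le CA^3,\qquad\sum_jD_j\le(13x_0+CA^{-3})\|\cdot\|^2 .
\]
Fix $A$ large and $x_0$ small, depending only on $K$, so that $16K\sum_jD_j\le\frac14\|\cdot\|^2$. By Lemma~\ref{lem:Q}(2), the first term on the right of \eqref{eq:two} is at most $C_K|S|$.

{\it Most levels come for free.} Call $j$ {\sl bad} if $E_n<16Kh_j(n)$ for some $n$. By Lemma~\ref{lem:level}, the expected number of bad levels is $o(J)$. Fix $\gamma\in(0,1/2)$. For small $\delta$ there are at most $\gamma J$ bad levels with probability at least $1/2$.

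The number of subsets of $\{1,\dots,J\}$ of size at most $\gamma J$ is at most $e^{\mathfrak h(\gamma)J}$, where $\mathfrak h$ is the binary entropy. So there is a deterministic $S$ with $|S|\le\gamma J$ that equals the set of bad levels with probability at least $\frac12e^{-\mathfrak h(\gamma)J}$. On that event $E_n\ge16K\sum_{j\notin S}h_j(n)$ for all $n$, since the supports of the $h_j$ are disjoint. For this $S$, \eqref{eq:two} gives
\[
2\cQ(Kg_\delta^\di)\le\big(C_K\gamma+\mathfrak h(\gamma)\big)J+\log2 .
\]
Since $J\le\log(1/\delta)$ and $\gamma$ is arbitrary, the proof is complete.\qed

\section{The cost of a charge (proof of Proposition~\ref{pr:el})}\label{sec:charge}

Let $w:=W_L\el$. We bound $g^\el_\delta$ by a quadratic form that is small compared with $\|\cdot\|^2$ and has trace $O(1/\delta)$. The key fact is that the charge $n(\square):=\sum_{i\in\square}n_i$ of a cube is an integer, so that $|n(\square)|\le n(\square)^2$.

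\smallskip
{\it Step 1: reduction to shells.} Let $A\ge32$ be a power of $2$, and let $R$ be the power of $2$ in $[A/\delta,2A/\delta)$. For $\rho\in\{2A,4A,\dots,R\}$ put $F_\rho:=(\chi_\rho-\chi_{\rho/2})w$. Then $w=\chi_Aw+\sum_\rho F_\rho+u_R$. We claim that
\begin{equation}\label{eq:shell}
g_\delta^\el(n)\le x_0|n\ind_{B_A}|^2+\frac4\delta(u_R\cdot n)^2+2\sum_\rho|F_\rho\cdot n| .
\end{equation}
If $n$ has a nonzero entry in $B_A$, the first term suffices. If not, the second term suffices when $|u_R\cdot n|\ge|w\cdot n|/2$, and the third suffices otherwise. By Lemma~\ref{lem:tail}, the second term has trace at most $C/A$.

\smallskip
{\it Step 2: decomposition into cubes.} Fix $\rho$ and write $F=F_\rho$. Let $\pi_\ell$ be the uniform probability on $\square_\ell$, let $\check\pi_\ell$ be its reflection, and put $k_\ell:=\pi_\ell*\check\pi_\ell$. Then $k_1$ is the unit mass at $0$, and $k_{2\ell}=k_\ell*\nu_\ell$ for a symmetric probability $\nu_\ell$ on $\{-\ell,0,\ell\}^3$. Telescoping over the powers of two $\ell\le\rho/A$, we get
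\[
F=\sum_\ell\pi_\ell*c_\ell=\sum_{\ell}\sum_yc_\ell(y)\,\ell^{-3}\,\ind_{y+\square_\ell},
\]
where $c_\ell:=\check\pi_\ell*(F-\nu_\ell*F)$ for $\ell<\rho/A$, and $c_{\rho/A}:=\check\pi_{\rho/A}*F$. By (H2) and the symmetry of $\nu_\ell$,
\begin{equation}\label{eq:cl}
\sup|c_\ell|\le C\ell^2\rho^{-3}\quad(\ell<\rho/A),\qquad\sup|c_{\rho/A}|\le C\rho^{-1},
\end{equation}
with $C$ independent of $A$. All cubes with a nonzero coefficient lie in the annulus $B_{2\rho}\setminus B_{\rho/8}$. For integer $n$ we obtain
\[
|F_\rho\cdot n|\le D_\rho(n):=\sum_{\ell}\sum_y|c_\ell(y)|\,\ell^{-3}\,n(y+\square_\ell)^2 .
\]
By \eqref{eq:dir}, $\|\ind_{\square_\ell}\|_*^2\le7\ell^2$. With \eqref{eq:cl}, this gives
\begin{equation}\label{eq:trace}
\Tr D_\rho\le C\rho^3\sum_\ell\ell^{-1}\sup|c_\ell|\le CA\rho .
\end{equation}

{\it Step 3: Gauss's law.} Let $\psi$ solve $(-\Delta+L^{-2})\psi=n$. By \eqref{eq:dir} and duality, $\cE(\psi)\le\|n\|^2$. The charge of a cube $\square$ of side $\ell$ is the flux of $-\nabla\psi$ through its $6\ell^2$ boundary edges, plus $L^{-2}\sum_\square\psi$. Therefore
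\[
n(\square)^2\le12\ell^2\sum_{e\in\partial\square}|\nabla\psi(e)|^2+2L^{-4}\ell^3\sum_{i\in\square}\psi_i^2 .
\]
An edge lies on the boundary of $2\ell^2$ such cubes, and a site lies in $\ell^3$ of them. Let $\cE_\rho(\psi)$ be the part of $\cE(\psi)$ that comes from the sites and edges meeting $B_{2\rho}\setminus B_{\rho/8}$. Summing over cubes and using \eqref{eq:cl},
\[
D_\rho(n)\le24\,\cE_\rho(\psi)\sum_\ell\ell\sup|c_\ell|\le\frac CA\,\cE_\rho(\psi).
\]
The annuli have bounded overlap, so $\sum_\rho D_\rho\le(C/A)\|\cdot\|^2$.

\smallskip
{\it Step 4: conclusion.} By \eqref{eq:shell} and Step 2, $g_\delta^\el$ is bounded on $\Z^\Lambda$ by
\[
D(n):=x_0|n\ind_{B_A}|^2+\frac4\delta(u_R\cdot n)^2+2\sum_\rho D_\rho(n).
\]
By Steps 1 and 3, $D\le(13x_0+C/A)\|\cdot\|^2$. Fix $A$ large and $x_0$ small so that $KD\le\frac14\|\cdot\|^2$. Summing \eqref{eq:trace} over $\rho\le R$ gives $\Tr D\le C_A/\delta$. Lemma~\ref{lem:Q}(2) now yields $\cQ(Kg_\delta^\el)\le4K\Tr D\le C/\delta$.\qed

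\begin{thebibliography}{99}

\bibitem{BSE} S.~D. Baranovskii, B.~I. Shklovskii and A.~L. Efros, \emph{Elementary excitations in disordered systems with localized electrons}, Sov. Phys. JETP {\bf 51} (1980), 199.

\bibitem{CSS} T.~Chen, B.~Skinner and B.~I. Shklovskii, \emph{Coulomb gap triptych in a periodic array of metal nanocrystals}, Phys. Rev. Lett. {\bf 109} (2012), 126805.

\bibitem{D} R.~J. Duffin, \emph{Discrete potential theory}, Duke Math. J. {\bf 20} (1953), 233--251.

\bibitem{E} A.~L. Efros, \emph{Coulomb gap in disordered systems}, J. Phys. C {\bf 9} (1976), 2021.

\bibitem{ES} A.~L. Efros and B.~I. Shklovskii, \emph{Coulomb gap and low temperature conductivity of disordered systems}, J. Phys. C {\bf 8} (1975), L49.

\bibitem{ESS} A.~L. Efros, B.~Skinner and B.~I. Shklovskii, \emph{Coulomb gap in the one-particle density of states in three-dimensional systems with localized electrons}, Phys. Rev. B {\bf 84} (2011), 064204.

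\bibitem{KSL} D.~M. Kaplan, V.~A. Sverdlov and K.~K. Likharev, \emph{Coulomb gap, Coulomb blockade, and dynamic activation energy in frustrated single-electron arrays}, Phys. Rev. B {\bf 68} (2003), 045321.

\bibitem{MRD} A.~M\"obius, M.~Richter and B.~Drittler, \emph{Coulomb gap in two- and three-dimensional systems: simulation results for large samples}, Phys. Rev. B {\bf 45} (1992), 11568.

\bibitem{MP} M.~M\"uller and S.~Pankov, \emph{Mean-field theory for the three-dimensional Coulomb glass}, Phys. Rev. B {\bf 75} (2007), 144201.

\bibitem{MW} M.~M\"uller and M.~Wyart, \emph{Marginal stability in structural, spin, and electron glasses}, Annu. Rev. Condens. Matter Phys. {\bf 6} (2015), 177--200.

\bibitem{Sch} R.~Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{S} B.~I. Shklovskii, \emph{Half century of Efros--Shklovskii Coulomb gap. Romance with Coulomb interaction and disorder}, arXiv:2403.19793.

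\bibitem{V} G.~Voronoi, \emph{Nouvelles applications des param\`etres continus \`a la th\'eorie des formes quadratiques. Deuxi\`eme m\'emoire}, J. Reine Angew. Math. {\bf 134} (1908), 198--287.

\bibitem{ZS} J.~Zhang and B.~I. Shklovskii, \emph{Density of states and conductivity of a granular metal or an array of quantum dots}, Phys. Rev. B {\bf 70} (2004), 115317.

\end{thebibliography}
\end{document}
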